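# Gaussian fluctuations with GOE variance at polynomial scales on random hyperbolic surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rudnick and Rudnick–Wigman proved that smooth eigenvalue counts of a Weil–Petersson random hyperbolic surface have GOE variance and Gaussian fluctuations, provided the genus $g$ tends to infinity before the spectral window shrinks. We prove both statements for windows that shrink with the genus, down to width $g^{-c}$, with a rate of convergence. We deduce the same statistics for a single typical surface under energy averaging, and a lower bound of order $\log g$ for the variance of the Weyl remainder.

## 1. Introduction

Let $X$ be a closed hyperbolic surface of genus $g$, sampled from the Weil–Petersson probability measure $\mathbb P_g$. Write its Laplace eigenvalues as $\lambda_j=\frac14+r_j^2$, with $r_j\ge0$ when $\lambda_j\ge\frac14$. Fix a smooth real function $f\ne0$ supported in $[-1,1]$, and set
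$$N_{L,\tau}=\sum_{\lambda_j\ge1/4}f(L(r_j-\tau))-2(g-1)\int_0^\infty f(L(r-\tau))\,r\tanh(\pi r)\,dr .$$
This counts the eigenvalues in a window of width about $1/L$ and subtracts the Weyl term. The conjectures of Bohigas–Giannoni–Schmit [BGS] and Berry [Be] predict that such counts fluctuate as in the Gaussian Orthogonal Ensemble (GOE). They should therefore be Gaussian, with variance
$$\Sigma^2=2\int_{\mathbb R}|x|\,|\hat f(x)|^2dx,\qquad \hat f(x)=\frac1{2\pi}\int f(y)e^{-ixy}dy .$$

### Previous results

For test functions with $\hat f\in C_c^\infty$, Rudnick [R] proved that the variance tends to $\Sigma^2$ in the iterated limit $\lim_{L\to\infty}\lim_{g\to\infty}$. Rudnick and Wigman proved the central limit theorem in the same limit [RW1]. They also obtained the GOE energy variance for a typical surface, again letting $g\to\infty$ first, and averaging over an energy range that is superexponentially long in $L$ [RW2]. Naud [N], Maoz [Ma] and Moy [Mo] proved analogues for random covers.

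Kim and Tao [KT] proved a Weyl law with a power saving for random covers. They remark, without stating a theorem, that the polynomial method allows polynomially small windows in the variance problem for covers. For random regular graphs of fixed degree on $n$ vertices, Lee [L] proved the mesoscopic central limit theorem for windows much wider than $1/\log n$.

To my knowledge, no central limit theorem was known below the logarithmic scale in any of these models. The obstacle is that the trace formula involves geodesics of length up to about $L$. For $L\gg\log g$ their number exceeds every power of $g$, and direct Poisson approximation breaks down.

### New results

Let $d_W$ denote the 1-Wasserstein distance.

**Theorem 1.** There is an absolute constant $c>0$ with the following properties.

(a) For all large $g$, all $2\le L\le g^c$ and all $2/L\le\tau\le g^c$,
$$|\mathbb E_gN_{L,\tau}|+|\mathbb E_gN_{L,\tau}^2-\Sigma^2|+d_W\big(N_{L,\tau},\mathcal N(0,\Sigma^2)\big)\le C_f\Big(\frac1L+\frac1{(\tau L)^2}\Big).$$

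(b) Suppose instead that $f\neq0$ is real and even with $\hat f\in C_c^\infty$, as in [R, RW1]. Put $h(r)=f(L(r-\tau))+f(L(r+\tau))$. If $L\to\infty$, $\tau L\to\infty$ and $L,\tau\le g^c$, then
$$\sum_{j\ge1}h(r_j)-(g-1)\int_{\mathbb R}h(r)\,r\tanh(\pi r)\,dr\ \Longrightarrow\ \mathcal N(0,\Sigma^2).$$

The next two results concern a single typical surface. In both, $f$ is compactly supported.

**Theorem 2.** Fix $\tau_0>0$. Let $L\to\infty$ with $L\le g^c$, and let $I\subset[\tau_0,g^c]$ be intervals with $L|I|\to\infty$. Let $\vartheta$ be bounded and continuous, or let $\vartheta(x)=x^2$. Then
$$\mathbb E_g\Big|\frac1{|I|}\int_I\vartheta(N_{L,\tau})\,d\tau-\int\vartheta\,d\mathcal N(0,\Sigma^2)\Big|\to0 .$$

**Corollary 3.** Let $\mathcal E(r)=\#\{j:\lambda_j\le\frac14+r^2\}-2(g-1)\int_0^rs\tanh(\pi s)\,ds$. There is an absolute $c'>0$ such that, for fixed $0<a<b$, with probability tending to one,
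$$\inf_{z\in\mathbb R}\frac1{b-a}\int_a^b(\mathcal E(r)-z)^2dr\ge c'\log g .$$

The order $\log g$ is the one that the GOE predicts. The exponent $c$ is small and I have not computed it. The full range $L=o(g)$ remains open, as does Berry's conjecture in fixed genus.

### Method

We follow the scheme of Lee [L]. One truncates a cosine expansion of the test function, converts it into a sum over cycles, and replaces the cycles by a Poisson process. Only single traversals survive, and the universal variance comes from the asymptotics of the coefficients. Section 4 does this for surfaces.

Two further steps take the scheme past the logarithmic scale.

First, Section 3 transfers any fixed moment from the Poisson limit to genus polynomial in $L$. It uses the polynomial method [CGTV, MPvH] and the volume expansions of Hide, Macera and Thomas [HMT]. The loss in the $p$-th moment is $L^{Cp}/g$, so moments alone would give Gaussianity only for $L=g^{o(1)}$.

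Second, we use Stein's method, which needs only boundedly many moments. The exchangeable pair is a twist along a very long simple geodesic. It plays the role of the graph switchings of Johnson [J]. We show that mesoscopic statistics lie approximately in the range of the generator of this dynamics, in the spirit of [LLW]. This is the main new ingredient (Sections 5 and 6).

**Conventions.** A *geodesic* $\gamma$ or $\delta$ is closed, primitive and unoriented. We write $\|\cdot\|_g$ for the norm of $L^2(\mathbb P_g)$. Constants $C$ may change from line to line. They may depend on $f$ in Sections 4, 6 and 7, but exponents never do. The integer $q$ is always large.

## 2. Quoted results

**(Q1) Selberg's trace formula.** If $h$ is even and $\hat h\in C_c^\infty$, then
$$\sum_{j\ge0}h(r_j)=(g-1)\int_{\mathbb R}h(r)\,r\tanh(\pi r)\,dr+\sum_\gamma\sum_{k\ge1}\frac{\ell_\gamma\,\hat h(k\ell_\gamma)}{\sinh(k\ell_\gamma/2)} .$$

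**(Q2) Counting.** A compact hyperbolic surface of area $2\pi m$, with geodesic or empty boundary, has at most $Cme^t$ geodesics of length at most $t$ ([Bu, Theorem 4.1.6, Lemma 6.6.4] and doubling). We write $\mathsf n_t$ for this number on $X$. Also $\mathbb P_g(\mathrm{sys}\le\sigma)\le C\sigma^2$ [M2, Theorem 4.2]. Hence each moment of $\Lambda=1+\log^+(1/\mathrm{sys})$ is bounded uniformly in $g$.

**(Q3) Volume bounds** [M2, MZ]. Let $V_{h,n}(x)$ be the orbifold Weil–Petersson volume in genus $h$ with boundary lengths $x$. Put $|x|=\sum x_i$, $V_{h,n}=V_{h,n}(0)$ and $m=2h-2+n$. Then
$$V_{h,n}(x)\le Ce^{|x|/2}(4\pi^2)^m\,m!,\qquad V_g\ge C^{-1}g^{-2}(4\pi^2)^{2g-2}(2g-2)!\,.$$
These follow from $V_{h,n}(x)\le e^{|x|/2}V_{h,n}$, from $V_{h-1,n+4}\le V_{h,n+2}$, and from the asymptotics for $n\le3$.

**(Q4) Effective expansions** ([HMT, Theorem 4.2, Lemma 4.18], restated in [H+, Theorems 2.5, 2.6]). Let $k\ge2$ and $n,|x|\le k$. For $g\ge k^C$, each of
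$$e^{-|x|/2}\frac{V_{g,n}(x)}{V_{g,n}},\qquad\frac{4\pi^2(2g-2+n)V_{g,n}}{V_{g,n+1}},\qquad\frac{V_{g-1,n+2}}{V_{g,n}}$$
is within $(k^C/g)^k$ of a polynomial in $1/g$ of degree less than $k$. Its $j$-th coefficient is continuous in $x$ and has modulus at most $k^{Cj}$. The three constant terms are $e^{-|x|/2}\mathsf s(x)$, $1$ and $1$, where $\mathsf s(x)=\prod_i\frac{\sinh(x_i/2)}{x_i/2}$.

**(Q5) Spectral gap** [HMT, Theorem 1.1]. There is $c_1>0$ with $\mathbb P_g(\lambda_1\ge\frac14-g^{-c_1})\to1$. We use this only for Theorem 1(b).

**Lemma 2.1.** Let $0\le n\le2a\le k$ and $|x|\le k$. For $g\ge k^C$, the ratio $V_{g-a,n}(x)/V_g$ is within $(k^C/g)^k$ of a polynomial in $1/g$ of degree less than $k$, with coefficients continuous in $x$. As $g\to\infty$, the ratio is asymptotic to $(8\pi^2g)^{n-2a}\mathsf s(x)$.

*Proof.* Write
$$\frac{V_{g-a,n}(x)}{V_g}=\frac{V_{g-a,n}(x)}{V_{g-a,n}}\prod_{j=n}^{2a-1}\frac{V_{g-a,j}}{V_{g-a,j+1}}\prod_{i=0}^{a-1}\frac{V_{g-i-1,2i+2}}{V_{g-i,2i}} .$$
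Put $y=1/g$, so that $1/(g-i)=y/(1-iy)$. By (Q4), with a larger $C$, each factor is within $(k^C/g)^k$ of a function of $y$ that is holomorphic on $|y|\le k^{-C}$. That function is bounded there by $2$, or by $2e^k$ for the first factor. Multiply the $O(k)$ factors, and truncate the Taylor series using Cauchy's estimates. ∎

## 3. From the Poisson limit to polynomial genus

### 3.1 Regions and hulls

A *region* $U\subset X$ is a disjoint union, possibly empty, of simple geodesics and compact embedded subsurfaces with geodesic boundary. Put $m(U)=\mathrm{area}(U)/2\pi$. Let $n(U)$ be the number of boundary curves and $|\partial U|$ their total length. An isolated geodesic counts twice in both.

Let $E$ be a finite union of regions, geodesics, and geodesic arcs ending on these. Let $\mathrm{per}(E)$ be the boundary length of $X$ cut along $E$. Each component of $X\setminus E$ has convex boundary. It is therefore a disc, an annulus, or a core with geodesic boundary together with surrounding annuli. The *hull* $[E]$ is the complement of the interiors of the cores.

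The hull is the smallest region containing $E$, because an open subsurface with geodesic boundary that avoids $E$ lies in a core. In particular, the hull of a family of geodesics depends, up to isotopy, only on their homotopy classes. Straightening shortens curves, and a hyperbolic disc or annulus has area at most its perimeter. So, as in [WX],
$$|\partial[E]|\le\mathrm{per}(E),\qquad\mathrm{area}[E]\le\mathrm{area}(E)+2\,\mathrm{per}(E).\tag{3.1}$$

Call a function $\Phi$ on surfaces of genus $g>q$ **$q$-local** if
$$\Phi(X)=\sum_{U\subset X}\varphi(U).$$
Here $\varphi$ is a measurable function of the oriented isometry class of the region $U$, independent of $g$. We require that $|\varphi|\le q^q$, and that $\varphi(U)=0$ unless $m(U),n(U),|\partial U|\le q$.

Write $S_H=\sum_\gamma H(\ell_\gamma)$.

**Lemma 3.1.** If $H$ is supported in $(0,q]$ and $|H|\le e^q$, then $S_H$ is $Cq$-local. Sums and products of two $q$-local functions are $Cq$-local.

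*Proof.* For $S_H$, group the geodesics by their hulls and use (3.1) and (Q2).

For a product, group the pairs $(U_1,U_2)$ by $U=[U_1\cup U_2]$. By (3.1) we have $m(U),n(U),|\partial U|\le Cq$. By (Q2), $\sum_{\gamma\subset U}e^{-2\ell_\gamma}\le Cq$. So $U$ contains at most $e^{2q}(Cq)^q$ multicurves with at most $q$ components and total length at most $q$. Each of them bounds at most $2^{Cq}$ regions in $U$. ∎

We use Mirzakhani's integration formula [M1], arranged by local type as in [AM]:
$$\mathbb E_g\Phi=\sum_{\mathsf t}\int\varphi(U)\,\frac{\mathcal V_{g,\mathsf t}(x)}{V_g}\,d\mu_{\mathsf t}(U).\tag{3.2}$$
Here $\mathsf t$ runs over the topological types of regions, and $x$ lists the $n(U)$ boundary lengths. The measure $\mu_{\mathsf t}$ does not depend on $g$. It is the Weil–Petersson measure of $U$, times a factor $x_i\,dx_i$ for each distinct boundary geodesic, times a symmetry factor in $(0,1]$. Finally, $\mathcal V_{g,\mathsf t}(x)=\sum\prod_iV_{g_i,n_i}(x_{I_i})$. This sum runs over the partitions $(I_i)$ of the boundary curves and the genera $g_i$ that complete $U$ to a connected surface of genus $g$.

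### 3.2 The transfer lemma

**Lemma 3.2.** Let $\Phi$ be $q$-local.

(i) $\mathbb E_g\Phi$ has an asymptotic expansion $\sum_{j\ge0}a_j(\Phi)g^{-j}$. If $\varphi(U)=0$ whenever $m(U)<j$, then $a_i=0$ for $i<j$, and
$$a_j=(8\pi^2)^{-j}\sum_{m(\mathsf t)=j}\int\varphi\,\mathsf s(x)\,d\mu_{\mathsf t}.\tag{3.3}$$

(ii) Suppose that $|\mathbb E_g\Phi|\le Mg^B$ for all $g\ge q^B$, where $M\ge1$ and $B\ge2$ is an integer. Then there is $C=C(B)$ such that, for $0\le J\le3$ and $g\ge q^C$,
$$|a_J|\le Mq^C,\qquad\Big|\mathbb E_g\Phi-\sum_{j<J}a_jg^{-j}\Big|\le Mq^Cg^{-J}.$$

*Proof.* Take $k\ge q$ and $g\ge k^C$. By (Q3), the support of $\varphi$ has total $\mu$-mass at most $q^{Cq}$. In a term of $\mathcal V_{g,\mathsf t}$, let $m_1\ge m_2\ge\cdots$ be the absolute Euler characteristics of the complementary pieces. Put $t=m_2+m_3+\cdots$.

If $t>3k$, log-convexity of the factorial gives $\prod m_i!\le(2g-2-3k)!\,(3k)!$. There are at most $(2qg)^q$ terms in all. By (Q3), those with $t>3k$ contribute at most $k^{Ck}g^{q+2-3k}\le(k^C/g)^k$.

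There are at most $k^{Ck}$ terms with $t\le3k$. In each, the largest piece has signature $(g-a,n')$ with $2a=m(U)+t+n'\le5k$. The other pieces do not depend on $g$, and the product of their volumes is at most $k^{Ck}$. Lemma 2.1 therefore gives a polynomial $p$ of degree less than $5k$ with
$$|\mathbb E_g\Phi-p(1/g)|\le(k^C/g)^k\qquad(g\ge k^C).\tag{3.4}$$
Each such term has order $g^{-m(U)-t}$, and $t=0$ exactly when the complement is connected. This proves (i).

For (ii), take $k=q$ and let $\Pi(y)=y^Bp(y)$, of degree $d<5q+B$. Choose an integer $g_0=q^C\ge4d^2$ so that $|\Pi(1/g)|\le2M$ for all $g\ge g_0$. On $[0,1/g_0]$, Markov's inequality for polynomials gives $\|\Pi'\|_\infty\le2d^2g_0\|\Pi\|_\infty$. Every point of this interval is within $g_0^{-2}$ of some $1/g$ with $g\ge g_0$. Hence $\|\Pi\|_\infty\le2M+\frac12\|\Pi\|_\infty$.

Iterating Markov's inequality gives $\|\Pi^{(j)}\|_\infty\le4M(2d^2g_0)^j$. Now apply Taylor's theorem at order $B+J$, divide by $y^B$, and use (3.4). ∎

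Let
$$d\nu=\frac{2\sinh^2(\ell/2)}{\ell}\,d\ell,\qquad\|H\|_\nu^2=\int H^2d\nu,\qquad S_H^\circ=S_H-\int H\,d\nu .$$
A region with $m=0$ consists of some number $j$ of disjoint simple geodesics, and its symmetry factor is $2^{-j}/j!$. So (3.3) gives the moments of the Mirzakhani–Petri Poisson process [MP]:
$$a_0(S_H^\circ)=0,\qquad a_0\big((S_H^\circ)^2\big)=\|H\|_\nu^2 .\tag{3.5}$$

Call $H$ **$q$-tame** if it is supported in $(0,q]$, satisfies $|H|\le q$ and $\|H\|_\nu\le q$, and
$$(\mathbb E_gS_H^8)^{1/8}\le g^2\quad\text{for all }g\ge q^5 .$$
For such $H$, Lemma 3.2 gives $|\int H\,d\nu|\le q^C$. Applying the lemma again gives
$$|\mathbb E_gS_H^\circ|+\big|\,\|S_H^\circ\|_g^2-\|H\|_\nu^2\,\big|\le q^C/g\qquad(g\ge q^C).\tag{3.6}$$

## 4. Single traversals and the variance

In Sections 4, 6 and 7 we set $q=\lceil g^\epsilon\rceil$ and $Q=g^c$. We choose the absolute constant $\epsilon\le1$ so small that $q^C\le g^{1/4}$ for the exponents $C$ in (3.6) and in Proposition 5.1 below. We then take $c=\min(\epsilon/100,c_1/5)$. Put
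$$\Theta=L^{-1}+(\tau L)^{-2}.$$

Call a real smooth function $F$ on $[0,\infty)$, depending on $g$, *admissible* if
$$|F^{(j)}(\lambda)|\le C_{j,n}\,Q^{10(j+n+1)}(1+\lambda)^{-n}\quad\text{for all }j,n\ge0 .$$
We use two constructions.

**(A)** In the setting of Theorem 1(a), let $F(\frac14+r^2)=f(L(r-\tau))$ for $r\ge0$, and let $F=0$ on $[0,\frac14]$. On the support we have $1/L\le r\le2Q$, so $F$ is admissible.

**(B)** Let $h$ be even, entire and real on $\mathbb R$. Suppose that $|h(r)|\le C_nQ^{n+2}(1+|r|)^{-n}$ for $|\mathrm{Im}\,r|\le2Q^{-2}$ and all $n$. Put
$$F(\lambda)=h\big(\sqrt{\lambda-1/4}\big)\,\chi\big(Q^4(1/4-\lambda)\big),$$
where $\chi$ is smooth, equals $1$ on $(-\infty,\frac12]$ and vanishes on $[1,\infty)$. Cauchy's estimates on discs of radius $Q^{-4}$ show that $F$ is admissible.

In both cases $F(0)=0$.

**Lemma 4.1.** Let $F$ be admissible, and put $h(r)=F(\frac14+r^2)$ for real $r$. There is a real even smooth $\phi$, supported in $[-q,q]$, with
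$$\|\phi-\hat h\|_\infty+\Big|\int_{\mathbb R}\phi-h(0)\Big|+\Big|\int_{\mathbb R}\phi(\ell)\cosh\tfrac\ell2\,d\ell-F(0)\Big|=O(g^{-10}).\tag{4.1}$$
Moreover, the functions
$$H(\ell)=\frac{\ell\,\phi(\ell)}{\sinh(\ell/2)},\qquad H^{\rm rep}(\ell)=\sum_{k\ge2}\frac{\ell\,\phi(k\ell)}{\sinh(k\ell/2)}$$
satisfy, in genus $g$,
$$\sum_jF(\lambda_j)-(g-1)\int_{\mathbb R}h(r)\,r\tanh(\pi r)\,dr=S_H+S_{H^{\rm rep}}+O(g^{-9}\Lambda).\tag{4.2}$$
In every genus $g'$ they satisfy
$$|S_H|+S_{|H^{\rm rep}|}\le Cq^3g'\Lambda.\tag{4.3}$$

*Proof.* We first bound the number of eigenvalues. Fix an even $h_0$ such that $\hat h_0$ is smooth and supported in $[-1,1]$, $h_0\ge0$ on $\mathbb R$, and $h_0\ge1$ on $[-1,1]\cup i\mathbb R$. Applying (Q1) and (Q2) to $h_0(r/t)$ shows that at most $Cg't^2\Lambda$ eigenvalues lie below $t^2$, for $t\ge1$. Hence
$$\sum_j(1+\lambda_j)^{-2}\le Cg'\Lambda.\tag{4.4}$$

The function $\eta_0(s)=F(s^2)$ satisfies $|\eta_0^{(j)}(s)|\le C_jQ^{30(j+1)}(1+|s|)^{-4}$. Define $\eta$ by multiplying $\hat\eta_0(x)$ by $\chi(|x|/q)$. This is convolution with a Schwartz kernel of width $1/q$, with integral $1$ and vanishing higher moments. Taylor's theorem, with a large fixed $j$, gives
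$$(1+|s|)^4|\eta(s)-\eta_0(s)|\le C_jQ^{30(j+1)}q^{-j}=O(g^{-10}).\tag{4.5}$$
In particular, $|\eta(s)|\le q(1+|s|)^{-4}$.

The function $\tilde h(r)=\eta(\sqrt{r^2+1/4})$ is even, entire of exponential type at most $q$, and rapidly decreasing on $\mathbb R$. Let $\phi$ be its Fourier transform. By the Paley–Wiener theorem, $\phi$ is supported in $[-q,q]$. We have $\int\phi=\tilde h(0)$ and $\int\phi\cosh(\ell/2)=\tilde h(i/2)=\eta(0)$, so (4.1) follows from (4.5).

For *every* eigenvalue, including those below $\frac14$, we have $\tilde h(r_j)=\eta(\sqrt{\lambda_j})$. So (Q1), (4.4) and (4.5) give (4.2). They also give $|S_H+S_{H^{\rm rep}}|\le Cqg'\Lambda$. Finally,
$$|H^{\rm rep}(\ell)|\le C\|\phi\|_\infty\begin{cases}\log(e/\ell),&\ell<1,\\ \ell e^{-\ell},&1\le\ell\le q,\end{cases}\tag{4.6}$$
and $\|\phi\|_\infty\le Cq$. With (Q2) this gives (4.3). ∎

Now put $h(r)=f(L(r-\tau))+f(L(-r-\tau))$. Define $F$ by (A) for Theorem 1(a), and by (B) for Theorem 1(b). Let $N$ be the left side of (4.2).

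In case (a), $N=N_{L,\tau}$. In case (b), by (Q5), $N$ equals the statistic of the theorem with probability tending to one. It therefore suffices to prove the estimate of Theorem 1(a) for $N$ in both cases.

We have
$$\hat h(\ell)=\frac2L\,\mathrm{Re}\big(e^{-i\tau\ell}\hat f(\ell/L)\big).\tag{4.7}$$
Thus $\|\phi\|_\infty\le C/L$. By (4.1) and the decay of $\hat f$, also $\int(1+\ell^2)(\phi-\hat h)^2d\ell=O(g^{-10})$. Two integrations by parts give
$$2\int_0^\infty\ell\,\hat h(\ell)^2d\ell=4\int_0^\infty x|\hat f(x)|^2dx+4\,\mathrm{Re}\int_0^\infty x\hat f(x)^2e^{-2i\tau Lx}dx=\Sigma^2+O((\tau L)^{-2}).$$
Since $\|H\|_\nu^2=2\int_0^\infty\ell\phi^2\,d\ell$, we obtain
$$\|H\|_\nu^2=\Sigma^2+O(\Theta),\qquad\int\ell H^2d\nu\le CL.\tag{4.8}$$
Together with (4.3), this shows that $H$ is $q$-tame. Put $W=S_H^\circ$.

**Lemma 4.2.** $\|N-W\|_g\le C\Theta$.

*Proof.* By (4.1) and $F(0)=0$,
$$\int H\,d\nu=\int_{\mathbb R}\phi\cosh\tfrac\ell2\,d\ell-2\int_0^\infty\phi\,e^{-\ell/2}d\ell=O(1/L).$$

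By (4.6), geodesics shorter than $1$ contribute at most $CL^{-1}\Lambda\mathsf n_1$ to $S_{H^{\rm rep}}$. Lemma 3.2(i) shows that $\mathbb E_g\mathsf n_1^4$ is bounded. So this contribution has norm $O(1/L)$.

The function $H'=H^{\rm rep}\mathbf 1_{\ell\ge1}$ is $q$-tame, and $\|H'\|_\nu=O(1/L)$ by (4.6). In its integral, the terms with $k\ge3$ contribute $O(1/L)$. Hence
$$\int H'd\nu=\int_1^\infty\phi(2\ell)\tanh\tfrac\ell2\,d\ell+O(1/L)=\tfrac14h(0)+O(1/L)=O(\Theta).$$
Now (3.6) gives $\|S_{H'}\|_g=O(\Theta)$, and (4.2) completes the proof. ∎

Lemma 4.2, (3.6) and (4.8) prove the assertions about $\mathbb E_gN$ and $\mathbb E_gN^2$. It remains to show that $W$ is nearly Gaussian.

## 5. Random twists

In this section $q$ is a free large parameter. Put
$$R=q^3,\qquad g_*=\lceil e^{q^2}\rceil,\qquad w(\ell)=\frac{\pi^2\,\mathbf 1_{[R-1,R]}(\ell)}{\sinh^2(\ell/2)} .$$
Thus $e^{Cq}$ is smaller than any fixed positive power of $g_*$, and $g_*^C$ is smaller than any fixed positive power of $e^R$.

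### 5.1 The dynamics

For a simple geodesic $\delta$, let $X^{\delta,\pm}$ be the surface obtained from $X$ by twisting a distance $\pm1$ along $\delta$. For a function $\xi(X,X')$ of two surfaces, put
$$\mathcal A[\xi](X)=\frac12\sum_{\delta\text{ simple}}\sum_\pm w(\ell_\delta)\,\xi(X,X^{\delta,\pm}).$$
By (Q2), $\mathcal A[1]\le Cg$. By Wolpert's formula for the symplectic form, twisting preserves the Weil–Petersson measure on the space of pairs $(X,\delta)$. Therefore
$$\mathbb E_g\mathcal A[\xi(X,X')]=\mathbb E_g\mathcal A[\xi(X',X)].\tag{5.1}$$
We write $\Delta\Phi=\Phi(X')-\Phi(X)$.

Suppose a geodesic of length $\ell$ crosses $\delta$ exactly once, at angle $\theta$. The twist multiplies its holonomy by a unit translation along a lift of $\delta$. Taking traces, its new length $\ell'$ satisfies
$$\cosh\tfrac{\ell'}2=\cosh\tfrac\ell2\cosh\tfrac12\pm\sinh\tfrac\ell2\sinh\tfrac12\cos\theta.\tag{5.2}$$
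If $\theta$ has law $\frac12\sin\theta\,d\theta$ on $(0,\pi)$, then $\ell'$ has law
$$P(\ell,d\ell')=\frac{\sinh(\ell'/2)}{4\sinh(1/2)\sinh(\ell/2)}\,\mathbf 1_{|\ell-1|<\ell'<\ell+1}\,d\ell' .\tag{5.3}$$
The measure $\ell\,\nu(d\ell)P(\ell,d\ell')$ is symmetric in $\ell$ and $\ell'$.

Let $1\le k\le4$, and let $H_0,H_1,\dots,H_k$ be $q$-tame. Define
$$D=\mathcal A\Big[\prod_{i=1}^k\Delta S_{H_i}\Big],\qquad K(\ell)=\ell\int\prod_{i=1}^k\big(H_i(\ell')-H_i(\ell)\big)\,P(\ell,d\ell').$$

**Proposition 5.1.** For $q^C\le g\le e^q$,
$$\Big\|gD-\int K\,d\nu-S_{H_0}^\circ\Big\|_g\le\|K-H_0\|_\nu+q^Cg^{-1/2}.$$

We deduce this from an estimate in the single, much larger genus $g_*$, where losses of size $e^{Cq}$ are harmless.

**Lemma 5.2.** $\|g_*D-S_K\|_{g_*}\le e^{Cq}g_*^{-1/4}$.

Both proofs use the following expansion of $D$. A twist along $\delta$ changes only the lengths of geodesics that cross $\delta$. So $D$ is a sum over **terms** $(\delta,\pm,\gamma_1,\dots,\gamma_k)$. In a term, $w(\ell_\delta)\neq0$, and each $\gamma_i$ crosses $\delta$ and has length at most $q$ on $X$ or on $X^{\delta,\pm}$. There are at most $e^{R+Cq}g^5$ terms, and each contributes at most $Cq^4e^{-R}$ in modulus.

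Let $T$ be the hull of the curves in a term. It is connected, and
$$1\le m(T)\le CR,\qquad|\partial T|\le2R+8q.\tag{5.4}$$
To see this, first apply (3.1) on $X^{\delta,\pm}$ to $\delta$ and those $\gamma_i$ that are short there. Twisting back changes neither the area nor the boundary length of their hull. Then add the remaining $\gamma_i$ on $X$ and apply (3.1) again.

The contribution of a term is determined inside $T$. Hence $D$ is $CR$-local, and only regions with $m\ge1$ occur in it.

*Proof of Proposition 5.1, assuming Lemma 5.2.* Put $Z=\int K\,d\nu+S_{H_0}^\circ$. By the symmetry of $\ell\nu P$, we have $\int K\,d\nu=0$ if $k=1$. If $k\ge2$, symmetry and Cauchy–Schwarz give $|\int K\,d\nu|\le Cq^5$. So $\|Z\|_g\le g^3$ for all $g\ge q^C$. By Cauchy–Schwarz, (5.1) and tameness,
$$\mathbb E_gD^2\le Cg^2\sum_{i=1}^k\mathbb E_gS_{H_i}^{2k}\le Cg^{18}.$$

We may therefore apply Lemma 3.2(ii) to $D^2$, $DZ$ and $Z^2$, with $J=3,2,1$ respectively. Since $a_0(D^2)=0$, we get
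$$u_g:=\|gD-Z\|_g^2=\alpha g+\alpha'+O(q^C/g)\qquad\text{for all }g\ge q^C,$$
with $\alpha,\alpha'$ independent of $g$. As $u_g\ge0$ for all such $g$, we have $\alpha\ge0$. Consequently
$$u_g\le u_{g_*}+O(q^C/g)\qquad(q^C\le g\le g_*).$$

Next, $S_K-Z=S_{K-H_0}^\circ$ is bounded by $e^{Cq}g$ in every genus $g$. Lemma 3.2(ii) and (3.5) give
$$\|S_K-Z\|_{g_*}^2=\|K-H_0\|_\nu^2+O(e^{Cq}/g_*).$$
With Lemma 5.2 this yields $\sqrt{u_{g_*}}\le\|K-H_0\|_\nu+e^{Cq}g_*^{-1/4}$. The last summand is at most $g^{-1/2}$ when $g\le e^q$. ∎

### 5.2 Proof of Lemma 5.2

Expectations below are taken at $g=g_*$. Pointwise bounds hold in every genus, as Lemma 3.2(ii) requires.

A **good pair** $(\gamma,\delta)$ consists of two simple geodesics that cross exactly once, with $\ell_\gamma\le q+1$ and $w(\ell_\delta)\ne0$. A term is *good* if $\gamma_1=\dots=\gamma_k=\gamma$ and $(\gamma,\delta)$ is a good pair. Otherwise it is *bad*.

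**Step 1: two negligible families.** Let $\mathcal F$ be a family whose elements consist of two terms, or of two good pairs. Suppose that membership is determined inside the joint hull $U$ of all the curves. Then $\Phi=e^{-2R}\#\mathcal F$ is $CR$-local and is at most $e^{Cq}g^{10}$. We claim that
$$g^2\,\mathbb E_g\Phi\le e^{Cq}/g\tag{5.5}$$
in each of the following cases:

- (I) $m(U)\ge3$ throughout $\mathcal F$;
- (II) $m(U)\le2$ and $|\partial U|\le3R+3q$ throughout $\mathcal F$.

Case (I) is Lemma 3.2 with $J=3$.

In case (II), put $\sigma=g^{-7}$. By (Q2), surfaces with systole below $\sigma$ contribute at most $e^{Cq}g^{12}\sigma^2$ to the left side of (5.5). On the other surfaces we count the simple geodesics in $U$ as in [BS].

Every point of $U$ is within $C/\sigma$ of $\partial U$. Indeed, disjoint embedded discs of radius $\sigma/2$ can be placed along a shortest path to the boundary, and $\mathrm{area}(U)\le4\pi$. The cut locus of $\partial U$ is a spine with at most six edges. The orthogeodesics dual to these edges are disjoint, have length at most $C/\sigma$, and cut $U$ into polygons.

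Two geodesic segments shorter than $\sigma/2$ cross at most once. So a geodesic of length at most $R$ meets the arcs at most $CR\sigma^{-3}$ times. A simple geodesic in the interior of $U$ is determined by the number of its strands joining each pair of sides of each polygon. Hence $U$ contains at most $(R/\sigma)^C\le g^{C}$ simple geodesics of length at most $R$. With (Q2), at most $g^C$ elements of $\mathcal F$ have hull $U$.

The hull $U$ has no isolated geodesics, so $n(U)\le6$. By (3.2) and (Q3), the expected number of possible regions $U$ is at most $g^Ce^{3R/2}$. These surfaces therefore contribute at most $g^Ce^{-R/2}$, which proves (5.5).

**Step 2: bad terms.** We show that a bad term with $m(T)=1$ has $|\partial T|\le R+2q$.

Here $T$ is a one-holed torus, since $\delta$ lies in its interior. The only region of positive area in $T$ is $T$ itself. The length $|\partial T|$ is unchanged by the twist, so we may apply (3.1) on either surface. There are three cases.

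- Some $\gamma_i$ is not simple. Its hull is then $T$, so $|\partial T|\le2q$.
- Some $\gamma_i$ is simple and crosses $\delta$ at least twice. Then $\delta$ has a subarc of length at most $R/2$ with endpoints on $\gamma_i$. The hull of $\gamma_i$ and this arc is $T$, so $|\partial T|\le R+2q$.
- All the $\gamma_i$ are simple and cross $\delta$ once. Then they have length at most $q+1$ on $X$. Two of them are distinct, so they cross, and $|\partial T|\le4q+4$.

Now take two bad terms, with hulls $T$ and $T'$, whose joint hull has $m(U)\le2$. If $m(T)=2$ then $U=T$, and likewise for $T'$. Otherwise $|\partial U|\le|\partial T|+|\partial T'|\le2R+4q$. In each case, using (5.4), condition (II) holds. By Step 1, the sum $D^{\rm bad}$ of the bad terms satisfies
$$\|gD^{\rm bad}\|_g^2\le e^{Cq}/g.\tag{5.6}$$

**Step 3: reduction to one short geodesic.** By (5.2), the good terms sum to $\sum_\gamma\Psi(\gamma)$, where
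$$\Psi(\gamma)=\sum_{\delta:\,(\gamma,\delta)\text{ good}}w(\ell_\delta)\,\psi(\ell_\gamma,\theta),\qquad K(\ell)=\frac\ell2\int_0^\pi\psi(\ell,\theta)\sin\theta\,d\theta .$$
Here $\theta$ is the crossing angle, and $\psi$ is the average of $\prod_i(H_i(\ell')-H_i(\ell))$ over the two signs in (5.2). Thus $|\psi|\le Cq^4$, $\psi(\ell,\theta)=\psi(\ell,\pi-\theta)$, and $\psi=0$ for $\ell>q+1$.

We must bound $\Xi=\sum_\gamma(g\Psi(\gamma)-K(\ell_\gamma))$. This is linear in $\psi$, so we may treat the positive and negative parts separately and assume $\psi\ge0$. Steps 4–6 prove
$$\mathbb E_g\sum_\gamma\big(g\Psi(\gamma)-K(\ell_\gamma)\big)^2\le e^{Cq}/g.\tag{5.7}$$

This estimate suffices. Since $\mathsf n_{q+1}\le Ce^qg$, Lemma 3.2(ii) with $J=0$ gives $\mathbb E_g\mathsf n_{q+1}^{14}\le e^{Cq}$. So the event $\mathsf n_{q+1}>\sqrt g$ has probability at most $e^{Cq}g^{-7}$. On this event use $|\Xi|\le e^{Cq}g^3$. On its complement use Cauchy–Schwarz and (5.7). We get $\mathbb E_g\Xi^2\le e^{Cq}g^{-1/2}$, which with (5.6) proves the lemma.

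To prove (5.7) we expand the square. One of the three resulting sums is immediate from Lemma 3.2 and (3.5):
$$\mathbb E_g\sum_\gamma K(\ell_\gamma)^2=\|K\|_\nu^2+O(e^{Cq}/g).\tag{5.8}$$

**Step 4: coordinates on $\mathrm{PSL}_2(\mathbb R)$.** Let $c_1,c_2$ be co-oriented lines in $\mathbb H$. Consider the isometries $A$ for which $Ac_2$ lies at positive distance from $c_1$, on its positive side, and is co-oriented away from $c_1$.

Such an $A$ is determined by $(\rho,v_1,v_2)\in(0,\infty)\times c_1\times c_2$, where the common perpendicular has length $\rho$ and joins $v_1$ to $Av_2$. Up to fixed left and right factors, $A=\mathsf a_{v_1}\mathsf b_\rho\mathsf a_{-v_2}$, where $\mathsf a$ and $\mathsf b$ are the translation groups of two perpendicular lines. The Jacobian of this product is $\sinh\rho$. Hence
$$dA=\sinh\rho\,d\rho\,dv_1\,dv_2\tag{5.9}$$
is Haar measure. By bi-invariance, the normalization is the same for all $c_1,c_2$.

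When $c_1=c_2$, these $A$ are exactly the hyperbolic elements whose axis crosses $c_1$ in the positive direction. The crossing point is $p=(v_1+v_2)/2$. Let $\theta$ be the crossing angle, $\ell_A$ the translation length, and $t=v_1-v_2$. The axis passes through the midpoint of the perpendicular. Seen from $p$, this midpoint has Fermi coordinates $(t/2,\rho/2)$ and polar coordinates $(\ell_A/2,\theta)$. So $\sinh\frac\rho2=\sinh\frac{\ell_A}2\sin\theta$, and comparing the two area elements gives
$$\sinh\rho\,d\rho\,dt=4\sinh^2(\ell_A/2)\sin\theta\,d\ell_A\,d\theta .$$
Let $\Omega$ be the set of these $A$ for which $p$ lies in a given segment of length $\ell$. By the choice of $w$,
$$\frac1{8\pi^2}\int_\Omega w(\ell_A)\,\psi(\ell,\theta)\,dA=\frac{\ell}{8\pi^2}\iint w\,\psi\,\sinh\rho\,d\rho\,dt=K(\ell).\tag{5.10}$$

**Step 5: the cross term.** The hull $T$ of a good pair is a one-holed torus. The triple $(T,\gamma,\delta)$ has Fenchel–Nielsen coordinates $\ell=\ell_\gamma$, $t\in\mathbb R$ and $b=|\partial T|$. Its measure in (3.2) is $\frac12\,d\ell\,dt\,b\,db$, where the factor $\frac12$ comes from the elliptic involution.

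The holonomy of $\delta$ has the coordinates $(\rho,t)$ of Step 4 relative to a lift of $\gamma$. The hexagon formula in the pair of pants $T\setminus\gamma$ gives
$$\cosh\tfrac b2=\sinh^2\tfrac\ell2\,\cosh\rho-\cosh^2\tfrac\ell2 .$$
By (3.3), the coefficient of $1/g$ in a sum over good pairs is therefore computed with the measure
$$d\mu_1=\frac{\sinh(b/2)\,d\ell\,dt\,db}{8\pi^2}=\nu(d\ell)\,\frac{\ell\sinh\rho\,d\rho\,dt}{8\pi^2}.$$

The only constraint is $b>0$, which means $\sinh\frac\ell2\sinh\frac{\ell_\delta}2\sin\theta>1$. It excludes only parameters with $\ell\sin\theta\le Ce^{-R/2}$. So (5.10) gives
$$\|K\|_\nu^2-e^{Cq-R/2}\le\int K\,w\,\psi\,d\mu_1\le\|K\|_\nu^2.\tag{5.11}$$
The local function $\sum_\gamma\Psi(\gamma)K(\ell_\gamma)$ is at most $e^{Cq}g^2$. Lemma 3.2(ii) with $J=2$ yields
$$g\,\mathbb E_g\sum_\gamma\Psi(\gamma)K(\ell_\gamma)=\|K\|_\nu^2+O(e^{Cq}/g).\tag{5.12}$$

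**Step 6: the square term.** The sum $\sum_\gamma\Psi(\gamma)^2$ runs over two good pairs $(\gamma,\delta)$ and $(\gamma,\delta')$. Let $T=[\gamma\cup\delta]$, and let $U$ be the joint hull.

If $\delta'\subset T$, condition (II) of Step 1 holds. If $\delta'$ leaves $T$ at least twice, one of its excursions has length at most $R/2$. The hull $U_1$ of $T$ and this excursion has $m(U_1)=2$ and $|\partial U_1|\le3R+2q+2$. Either $U=U_1$, and (II) holds, or $m(U)\ge3$, and (I) holds. So these configurations are covered by (5.5).

Let $\Phi_1$ be the remaining sum, in which $\delta'$ leaves $T$ exactly once. The excursion is homotopic to a simple orthogeodesic $e$ of $X\setminus T$. Then $U$ is the union of $T$ and a pair of pants with boundary lengths $(b,x,y)$. In particular $m(U)=2$.

Orient $e$, which orders $x$ and $y$. Let $\rho$ now denote the length of $e$. Let $v_1,v_2\in\partial T$ be its feet, which cut $\partial T$ into arcs of lengths $z$ and $b-z$. The twist parameter along $\partial T$ is $v_1$. By (3.3), the coefficient of $g^{-2}$ in a sum over $(\gamma,\delta,e)$, with $e$ oriented, is computed with the measure
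$$\frac{\frac12\,d\ell\,dt\,db\,dv_1\cdot4\sinh\frac x2\sinh\frac y2\,dx\,dy}{(8\pi^2)^2}.$$
The pentagon formula gives $\cosh\frac x2=\sinh\frac z2\sinh\frac\rho2$ and $\cosh\frac y2=\sinh\frac{b-z}2\sinh\frac\rho2$. Differentiating,
$$2\sinh\tfrac x2\sinh\tfrac y2\,dx\,dy=\sinh\tfrac b2\,\sinh\rho\,d\rho\,dz .$$
The measure is therefore the restriction to a subdomain of
$$d\mu_1\cdot\frac{\sinh\rho\,d\rho\,dv_1\,dv_2}{8\pi^2}.\tag{5.13}$$

Fix $(T,\gamma,\delta)$. Choose a lift $\tilde T\subset\mathbb H$, a co-oriented lift of $\gamma$ in it, and a fundamental segment of that lift. These define the set $\Omega$ of (5.10). For boundary lines $c_1,c_2$ of $\tilde T$, let $\Omega(c_1,c_2)$ consist of the $A\in\Omega$ whose axis enters $\tilde T$ through $c_2$ and leaves through $c_1$. These sets are disjoint, and they do not depend on the geometry outside $T$.

Each $\delta'$ counted in $\Phi_1$ has a unique primitive holonomy $A\in\Omega$, which also orients it. This $A$ lies in some $\Omega(c_1,c_2)$. Since $\delta'$ leaves $T$ only once, the next lift of $T$ met by the axis is $A\tilde T$, entered through $Ac_2$. So the common perpendicular of $c_1$ and $Ac_2$ is a lift of $e$. Co-orient $c_1$ outward and $c_2$ inward. Then the coordinates (5.9) of $A$ are the length of $e$ and lifts of its two feet to $c_1$ and $c_2$.

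Thus $\delta'$ is determined by the oriented arc $e$, the pair $(c_1,c_2)$, and these two lifts. Since $\psi\ge0$, summing over all such data gives an upper bound. The sum over lifts unfolds the second factor of (5.13) into the Haar measure (5.9). For fixed $(T,\gamma,\delta)$, the integrated sum over $\delta'$ is therefore at most
$$\frac1{8\pi^2}\sum_{c_1,c_2}\int_{\Omega(c_1,c_2)}w(\ell_A)\,\psi(\ell,\theta)\,dA\le K(\ell),$$
by (5.10). With (5.11) this gives $a_2(\Phi_1)\le\|K\|_\nu^2$.

Also $a_0(\Phi_1)=a_1(\Phi_1)=0$ and $\Phi_1\le e^{Cq}g^3$. Lemma 3.2(ii) with $J=3$, together with (5.5), yields
$$g^2\,\mathbb E_g\sum_\gamma\Psi(\gamma)^2\le\|K\|_\nu^2+e^{Cq}/g.\tag{5.14}$$
Combining (5.8), (5.12) and (5.14) gives (5.7). This proves Lemma 5.2. ∎

## 6. The central limit theorem

We return to the function $H$ and the variable $W=S_H^\circ$ of Section 4.

### 6.1 Inverting the generator

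Put $\mathcal LG(\ell)=\ell\int(G(\ell')-G(\ell))\,P(\ell,d\ell')$.

**Lemma 6.1.** There is a $q$-tame $G$ with $\|\mathcal LG+H\|_\nu\le C/L$ and $|G(\ell)|+|H(\ell)|\le CL^{-1}e^{-\ell/3}$.

*Proof.* By (5.3), if $G=u/\sinh(\ell/2)$ then
$$\mathcal LG=-\frac{\ell\,(u-\mathsf Mu)}{\sinh(\ell/2)},\qquad\mathsf Mu(\ell)=\frac1{4\sinh(1/2)}\int_{|\ell-1|}^{\ell+1}u .\tag{6.1}$$
For $\ell\ge1$ we have $(1-\mathsf M)e^{-i\tau\ell}=\kappa e^{-i\tau\ell}$, where
$$\kappa=1-\frac{\sin\tau}{2\tau\sinh(1/2)}\in[0.04,\,2].$$

Let $\zeta$ be an even cutoff, with each derivative bounded uniformly in $L$, that equals $1$ for $2\le|\ell|\le L^2$ and vanishes unless $1\le|\ell|\le L^2+1$. Take $u=\kappa^{-1}\zeta\hat h$. We claim that
$$|u-\mathsf Mu-\hat h|\le CL^{-1}\mathbf 1_{\ell\le3}+CL^{-2}(1+\ell/L)^{-10}.\tag{6.2}$$
For $3\le\ell\le L^2-1$, this follows by freezing the slowly varying factor $\hat f(\ell/L)$ of (4.7) on $[\ell-1,\ell+1]$. For $\ell\ge L^2-1$ it follows from the decay of $\hat f$. For $\ell\le3$ it follows from $|\hat h|\le C/L$. The right side of (6.2) has norm $O(1/L)$ in $L^2(\ell\,d\ell)$.

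The even function $u(\ell)/|\ell|$ is supported in $|\ell|\le Q^2+1$, and its $n$-th derivative is $O(Q^n)$. So its inverse Fourier transform satisfies the hypothesis of construction (B). Lemma 4.1 gives a function $\phi_1$ within $O(g^{-10})$ of $u/|\ell|$, such that $G=\ell\phi_1/\sinh(\ell/2)$ satisfies (4.3).

We have $|\phi_1|\le C/L$ and $\|G\|_\nu\le C$. So $G$ is $q$-tame and the pointwise bound holds. Finally, (6.1), (6.2) and the closeness of $\phi$ to $\hat h$ give $\|\mathcal LG+H\|_\nu\le C/L$. ∎

### 6.2 Stein's identity

Let $Y=S_G$. We apply Proposition 5.1 four times. Its error term is at most $g^{-1/4}\le L^{-4}$.

Taking $k=1$, $H_1=G$ and $H_0=-H$ gives
$$\|g\mathcal A[\Delta Y]+W\|_g\le C/L.\tag{6.3}$$

In the other applications $k\ge2$ and $H_0=0$. The pointwise bound of Lemma 6.1 gives $|K|\le CL^{-k}\ell e^{-k\ell/3}$, and hence $\|K\|_\nu\le CL^{-k}$.

For $(H_1,H_2)=(G,H)$, the symmetry of $\ell\nu P$ and (4.8) give
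$$\int K\,d\nu=-2\int H\,\mathcal LG\,d\nu=2\Sigma^2+O(\Theta).$$
Therefore
$$\|g\mathcal A[\Delta Y\,\Delta W]-2\Sigma^2\|_g\le C\Theta.\tag{6.4}$$

For $(H,H)$ we have $\int K\,d\nu\le4\int\ell H^2d\nu\le CL$. For $(G,G,H,H)$ the pointwise bound gives $\int K\,d\nu\le CL^{-4}$. So
$$g\,\mathbb E_g\mathcal A[(\Delta W)^2]\le CL,\qquad g\,\mathbb E_g\mathcal A[(\Delta Y)^2(\Delta W)^2]\le CL^{-4}.$$
By Cauchy–Schwarz,
$$g\,\mathbb E_g\mathcal A\big[|\Delta Y|(\Delta W)^2\big]\le CL^{-3/2}.\tag{6.5}$$

Let $\vartheta$ be 1-Lipschitz. Stein's equation
$$\Sigma^2\beta'(x)-x\beta(x)=\vartheta(x)-\int\vartheta\,d\mathcal N(0,\Sigma^2)$$
has a solution for which $\beta$, $\beta'$ and $\beta''$ are bounded in terms of $\Sigma$ alone [CGS, Lemma 2.4].

The function $\Delta Y\cdot\big(\beta(W(X'))+\beta(W(X))\big)$ is antisymmetric in $(X,X')$. So (5.1) and Taylor's theorem give
$$0=2\,\mathbb E_g\big[\beta(W)\,\mathcal A[\Delta Y]\big]+\mathbb E_g\big[\beta'(W)\,\mathcal A[\Delta Y\Delta W]\big]+O\Big(\mathbb E_g\mathcal A\big[|\Delta Y|(\Delta W)^2\big]\Big).$$
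Multiply by $g$ and insert (6.3)–(6.5). The result is
$$\big|\mathbb E_g[\Sigma^2\beta'(W)-W\beta(W)]\big|\le C\Theta .$$
Thus $d_W(W,\mathcal N(0,\Sigma^2))\le C\Theta$. With Lemma 4.2, this completes the proof of Theorem 1. ∎

## 7. A single typical surface

*Proof of Theorem 2.* Take any sequences $\tau,\tau'\in I$ with $L|\tau-\tau'|\to\infty$. Fix real $a,a'$ with $0<|a|+|a'|\le1$. The functions $aH_\tau+a'H_{\tau'}$ and $aG_\tau+a'G_{\tau'}$ are $q$-tame and satisfy the conclusion of Lemma 6.1. The integration by parts that gave (4.8) also gives $\int H_\tau H_{\tau'}\,d\nu\to0$.

Section 6.2 and Lemma 4.2 therefore show that
$$aN_{L,\tau}+a'N_{L,\tau'}\Longrightarrow\mathcal N\big(0,(a^2+a'^2)\Sigma^2\big).$$
By the Cramér–Wold theorem, $(N_{L,\tau},N_{L,\tau'})$ converges to a pair of independent Gaussians.

The pairs with $L|\tau-\tau'|\le\sqrt{L|I|}$ form a vanishing fraction of $I\times I$. So for bounded continuous $\vartheta$, the average $|I|^{-1}\int_I\vartheta(N_{L,\tau})\,d\tau$ has the stated limiting mean, and its variance tends to zero.

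For $\vartheta(x)=x^2$, apply this to $\min(x^2,M)$. By Theorem 1(a), $\mathbb E_g[N_{L,\tau}^2-\min(N_{L,\tau}^2,M)]$ converges to its Gaussian value uniformly in $\tau\in I$. That value tends to zero as $M\to\infty$. ∎

*Proof of Corollary 3.* Fix one test function $f$, and let $I$ be the middle half of $[a,b]$. For large $L$, for $\tau\in I$ and for any $z$, integration by parts gives
$$N_{L,\tau}=-\int_a^b(\mathcal E(r)-z)\,Lf'(L(r-\tau))\,dr .$$
Let $\mathcal D$ be the set of powers of $2$ in $[g^{c/2},g^c]$. The sum $\sum_{j\in\mathbb Z}|2^{-j}\xi\,\hat f(2^{-j}\xi)|^2$ is bounded uniformly in $\xi$. So Plancherel's theorem gives
$$\sum_{L\in\mathcal D}\int_IN_{L,\tau}^2\,d\tau\le C_f\int_a^b(\mathcal E(r)-z)^2dr .$$
Theorem 2 applies to every sequence $L\in\mathcal D$, and hence uniformly over $\mathcal D$. So the left side, divided by $|I|\,\#\mathcal D$, converges in $L^1$ to $\Sigma^2$. Since $\#\mathcal D\sim\frac c2\log_2g$, the corollary follows. ∎
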